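\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{prop}[definition]{Proposition}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\D}{\textup{d}}
\newcommand{\del}{\partial}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\im}{\mathrm{im}\,}

\begin{document}

\title{A noncommutative nonlinear graviton for the full Einstein equations}
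\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the nonlinear graviton construction from half-flat metrics to all complex vacuum metrics. The twistor spaces are glued from pieces of the algebra of microdifferential operators on $\CP^3$, and the twistor line is replaced by a module. A single generic line module determines a four-manifold with a Weyl connection whose symmetric Ricci tensor vanishes, although no field equation has been imposed. After normalising the first quantum correction we obtain a bijection with germs of Ricci-flat metrics for which neither Weyl spinor is zero or of type N. The remaining vacuum metrics are included by adding a finite-dimensional datum, and a $2\times2$ matrix version allows a cosmological constant. This proves a form of Penrose's `palatial' proposal for the googly problem.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

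The nonlinear graviton construction \cite{P76} glues together pieces of $\CP^3$, finds a line in the resulting threefold, and obtains space-time as the space of deformations of this line. A field equation then holds automatically. Its well-known defect is that the equation is self-duality, so that the only Lorentzian solutions are conformally flat. To include both halves of the Weyl tensor is the `googly problem' \cite{ADM}. A solution for the Schwarzschild metric was given recently in \cite{AASS}, where the general nonlinear problem is described as unresolved.

One may hope for more from a twistor space whose coordinates do not commute. Brain and Majid \cite{BM} quantised the whole flat double fibration by cocycle twist and outlined the resulting Penrose-Ward transform; see also \cite{KKO}. There the twist comes from the conformal group and the field equations remain chiral. An older quantisation \cite{P68} makes the dual twistor a differential operator on twistor space. In his `palatial' programme \cite{P15} Penrose proposed that patching copies of this Heisenberg algebra should describe general Einstein space-times. Marcolli and Penrose \cite{MP} studied such gluing for self-dual manifolds and their connected sums, but to our knowledge the full Einstein equations have not been derived from it.

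In this paper we derive them. The right object to glue is the part of the Heisenberg algebra acting on twistor functions of homogeneity one, which is helicity $3/2$. In Section~2 we define a quantum twistor space to be any sheaf of filtered algebras locally isomorphic to the microdifferential operators on $\CP^3$, and a line in it to be a module resembling the delta functions along a line. Genericity of the line means that two $2\times4$ matrices have rank two. In Section~3 we show that one line determines a conformal four-manifold and a quantum correspondence space. Section~4 takes the direct image to space-time. The result is a rank four bundle with connection, and two connecting homomorphisms $a,b$ which give the two halves of its curvature. For a generic line, $\im a$ has rank at least two and $\ker b$ at most two. Since $ba=0$ they agree, and they form a parallel subbundle. This subbundle is the infinity twistor, and its existence is the vacuum equation.

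The main result is Theorem~\ref{main}. It gives a bijection between quantum twistor spaces with a line and an infinity twistor, and Weyl connections with skew Ricci tensor. For a generic line the infinity twistor exists and is unique. Ricci-flat metrics correspond to the `neutral' algebras, those whose first quantum correction is the standard one. In particular, a conformal four-manifold with neither Weyl spinor zero or of type N admits a neutral quantum twistor space \emph{if and only if} it is conformally Ricci-flat (Corollary~\ref{cor}). In Section~6 we use both helicities $\pm3/2$ and characterise in the same way the conformally Einstein manifolds with invertible Weyl tensor.

Several ingredients have a history. Our algebras live on LeBrun's space of null geodesics \cite{L83}. The Einstein equations have been expressed there by a section of an auxiliary bundle \cite{L85}, and, for generic curvature, by a commutative thickening of order six \cite{BaM,L91}. These are the closest earlier results. That the Rarita-Schwinger equation is consistent on Einstein backgrounds is basic to supergravity \cite{DZ,T}, and it led Penrose to look for twistors as spin $3/2$ charges \cite{P91}. We use it to pass from a metric to an algebra. The new direction is the opposite one, in which neither a space-time nor a wave equation is given. This also distinguishes our results from derivations of the Einstein equations by quantising a particle or string on a given background \cite{ACS,BMS}. The quantisation of contact manifolds is due to Kashiwara \cite{K}, and the microlocal view of the flat Penrose transform to D'Agnolo and Schapira \cite{DS}.

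The scope of the results should be made plain. They are local and holomorphic, and apply to real-analytic metrics by complexification. The gluing maps have to obey a cocycle condition, so we do not solve the Einstein equations in terms of free functions. We also make no claim that all homogeneities of the Heisenberg algebra can be glued at once.

\subsection{Conformal space-time and vacuum connections}

Everything in the paper is holomorphic, and space-time $M$ is a polydisc about a point $x$ which we shrink when necessary. An oriented conformal structure is described by rank two bundles $S,S'$ and a one-form $e$ giving an isomorphism $TM\cong\Hom(S',S)$, the null vectors being the maps of rank one. We write $V_{m,n}$ for the representation of the spin group with $m$ unprimed and $n$ primed symmetric indices. Thus $S,S'$ have types $V_{1,0},V_{0,1}$, and $\Lambda^2=\Lambda^+\oplus\Lambda^-$ has type $V_{2,0}\oplus V_{0,2}$. The Weyl spinors are $\Psi\in V_{4,0}$ and $\tilde\Psi\in V_{0,4}$. We call $\Psi$ \emph{null} if $\Psi_{ABCD}o^D=0$ for some $o\ne0$, that is, if it is zero or of type N.

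A Weyl connection is a torsion-free conformal connection. Each is induced by a pair of connections on $S,S'$ for which the covariant exterior derivative $\D e$ vanishes. The pair is unique up to adding the same scalar one-form to both, and we write $F,F'$ for its curvatures. A Weyl connection is determined by the connection it induces on $\mathbb P(S)$.

\begin{definition}
A vacuum connection is a Weyl connection whose Ricci tensor has zero symmetric part.
\end{definition}

If such a connection is flat on $\det TM$, it is the Levi-Civita connection of a Ricci-flat metric, unique up to a constant factor. We then call it \emph{metric}.

\begin{lemma}\label{vac}
(a) The kernel of $\wedge e:\Lambda^2\otimes S^*\to\Lambda^3\otimes S'^*$ is $V_{3,0}$.

(b) A Weyl connection is a vacuum connection if and only if it is induced by a pair with $F\wedge e=0$. This pair is unique up to isomorphism, and the connection is metric if and only if $\Tr F+\Tr F'=0$.
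\end{lemma}

\begin{proof}
(a) The source is $V_{3,0}\oplus V_{1,0}\oplus V_{1,2}$ and the target is $V_{1,0}\oplus V_{1,2}$. A product $\phi\otimes\sigma$ with $\sigma\neq0$ is killed only if $\phi$ is a multiple of the wedge product of the two components of $\sigma e$. So the map is nonzero on both $\Lambda^\pm\otimes S^*$, and Schur's lemma applies.

(b) Since $\D e=0$ we have $F\wedge e=e\wedge F'$. If this vanishes, (a) and its mirror image put $F$ in $V_{3,0}\otimes V_{1,0}=V_{4,0}\oplus V_{2,0}$ and $F'$ in $V_{0,4}\oplus V_{0,2}$. The symmetric Ricci tensor has type $V_{2,2}\oplus V_{0,0}$, so it vanishes. Moreover $\Tr F\in\Lambda^+$ and $\Tr F'\in\Lambda^-$, while $\det TM$ has curvature $2(\Tr F'-\Tr F)$. This gives the last assertion.

Conversely, for a vacuum connection the trace-free part $F_0$ of $F$ lies in $V_{4,0}\oplus V_{2,0}$. No nonzero scalar two-form is killed by $\wedge e$, so taking the trace-free part maps $V_{3,0}\otimes V_{1,0}$ isomorphically onto this space. Hence $(F_0+\phi)\wedge e=0$ for a unique scalar two-form $\phi$. Differentiating gives $\D\phi\wedge e=0$, so $\phi$ is closed. We can therefore adjust the scalar one-form to make $F=F_0+\phi$, uniquely up to an exact form.
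\end{proof}

\section{Quantum Twistor Spaces and their Lines}

The twistor Heisenberg algebra has generators $Z^\mu,W_\mu$ with
\[ [Z^\mu,Z^\nu]=[W_\mu,W_\nu]=0,\qquad [W_\mu,Z^\nu]=\delta^\nu_\mu.\]
It is a cocycle twist of $\C[Z,W]$ by translations. Its degree zero part acts on functions of homogeneity one in $Z$ as the differential operators on $\CO(1)\to\CP^3$. In order to glue we have to localise in both $Z$ and $W$, and this is what microdifferential operators do.

For a manifold $X$, let $\E_X$ be the sheaf on the projective cotangent bundle $P^*X$ of formal microdifferential operators \cite{SKK,Sch}. In coordinates these are series $\sum_{j\le k}p_j(y,\xi)$, with $p_j$ homogeneous of degree $j$ in $\xi$, multiplied by the rule
\[ p\bullet q=\sum_\alpha\frac1{\alpha!}\,\del_\xi^\alpha p\;\del_y^\alpha q .\]
The sheaf is filtered by the order $k$. Its graded pieces are the sheaves $\CO(k)$ of principal symbols, and the commutator induces the Poisson bracket.

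\begin{definition}
A quantum twistor space is a complex five-manifold $N$ with a sheaf $\A$ of filtered algebras such that $(N,\A)$ is locally isomorphic to $(P^*\CP^3,\E_{\CP^3})$.
\end{definition}

The Poisson bracket makes $N$ a contact manifold with contact line bundle $\gr_1\A$. Our modules, over $\A$ or $\E_X$, are left modules with a complete exhaustive filtration such that $\A_j\CL_k=\CL_{j+k}$, and isomorphisms preserve filtrations. A module has \emph{rank $r$ along} a submanifold if each $\gr_k\CL=\CL_k/\CL_{k-1}$ is a vector bundle of rank $r$ on that submanifold.

Consider the module of delta functions with values in $\CO(1)$ along a line in $\CP^3$. The normal bundle of the line is $\CO(1)^{\oplus2}$, so the module is generated by $\CO(1)\otimes\CO(2)$, and each normal derivative raises the degree by one. Microlocally it lives on the projective conormal bundle $\CP^1\times\CP^1$ and has graded pieces $\CO(k+3,k)$. We take this as the model.

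\begin{definition}
A line in $(N,\A)$ is an $\A$-module $\CL$ of rank one along a Legendrian submanifold $Q\cong\CP^1\times\CP^1$, with $\gr_k\CL\cong\CO(k+3,k)$ for all $k$.
\end{definition}

We shall make constant use of the cohomology of these bundles:
\begin{equation}\label{table}
\begin{array}{c|cccccc}
k&\ge0&-1&-2&-3&-4&\le-5\\ \hline
\text{nonzero groups}&H^0&\text{none}&H^1=V_{1,0}&H^1=V_{0,1}&\text{none}&H^2
\end{array}
\end{equation}
Because of the two gaps there are connecting homomorphisms
\begin{equation}\label{generic}
H^0(\gr_0\CL)\to H^1(\gr_{-2}\CL),\qquad H^1(\gr_{-3}\CL)\to H^2(\gr_{-5}\CL),
\end{equation}
of the forms $\C^4\to\C^2$ and $\C^2\to\C^4$. We also put $K(\CL)=H^1(Q,\CL_{-2})$, a space of dimension at most four, and let $K_0(\CL)$ be the subspace of classes which vanish in $H^1(Q,\CL_k)$ for large $k$.

\begin{definition}
The line is generic if both maps \eqref{generic} have rank two. An infinity twistor is a subspace $I$ with $K_0(\CL)\subseteq I\subseteq K(\CL)$ which maps isomorphically onto $H^1(\gr_{-2}\CL)$.
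\end{definition}

We need four standard local facts. See \cite[Ch.~II]{SKK} and \cite[Ch.~I]{Sch}, as well as \cite[\S5]{PS} for (L1), (L3) and \cite[\S3.4]{GS} for (L4).

\begin{itemize}
\item[(L1)] Every contact transformation is induced locally by an isomorphism of algebras of microdifferential operators. The centre of these algebras is $\C$.
\item[(L2)] Let $\F\subset P^*X$ be a hypersurface on which the contact form is nowhere zero. Locally, such an isomorphism takes $\F$ to $\{\xi_1=0\}$, and every module of rank $r$ along $\F$ becomes isomorphic to $(\E/\E\del_1)^r$. The endomorphisms of $\E/\E\del_1$ are the right multiplications by operators not involving $y_1,\del_1$.
\item[(L3)] Where $\xi_3\ne0$, every filtered automorphism of $\E_{\C^3}$ over the identity is locally conjugation by $P\del_3^c$, with $P$ invertible of order zero and $c\in\C$.
\item[(L4)] A module of rank one along the Legendrian $\{y_3=\xi_1=\xi_2=0\}$ has locally a generator $u$ of degree zero with relations $\del_1u=\del_2u=0$, $y_3\del_3u=\nu u$. The number $\nu\in\C$, which we call its exponent, is a complete local invariant, and the automorphisms of the module are the nonzero constants.
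\end{itemize}

Every Legendrian has the form in (L4) locally. Note that twisting a module by conjugation with $P\del_3^c$ adds $c$ to its exponent.

\section{The Quantum Correspondence Space}

A conformal four-manifold has a bundle $\F\subset P^*M$ of null covectors, with fibres $\CP^1\times\CP^1$. It is foliated by the lifted null geodesics. For small $M$ the leaf space $N$ is a contact manifold, and in the double fibration
\[ N\stackrel{\mu}{\longleftarrow}\F\longrightarrow M\]
the map $\mu$ embeds each fibre as a Legendrian \cite{L83}. The converse is also classical, and we recall it in the form we need.

\begin{prop}[\cite{L83,Mer}]\label{geom}
If $\CL$ is a line in $(N,\A)$, then near $Q$ the contact manifold $N$ is the space of null geodesics of a unique germ $(M,x)$ of an oriented conformal four-manifold, with $Q$ the fibre over $x$.
\end{prop}

\begin{proof}
The contact line bundle restricts to $\CO(1,1)$ on $Q$, and this has $H^1=0$. By Merkulov's theorem \cite{Mer} the Legendrian deformations of $Q$ form a manifold $M$ with tangent space $H^0(Q,\CO(1,1))\cong\C^4$. Let $\F$ be the total space of the family. The map $\mu:\F\to N$ is a submersion, since these sections generate the normal bundle $J^1\CO(1,1)$. The pull-back of the contact form vanishes on the fibres of $\F\to M$ and so defines a map $\F\to P^*M$, which on each fibre is the Segre embedding. Thus $\F$ is the bundle of null covectors of a conformal structure. The contact form of $P^*M$ restricts to the pull-back of that of $N$, so the fibres of $\mu$ are the characteristics of $\F$, which are the null geodesics. The bidegree of $\gr_0\CL$ distinguishes the two rulings and so orients $M$.
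\end{proof}

We now lift this to the algebras. By a \emph{wave module} we mean an $\E_M$-module $\M$ of rank one along $\F$ such that $\gr_k\M$ is $\CO(k+3,k)$ on each fibre. Let $\mathfrak m_x$ be the ideal of $x$ in $\CO_M$.

\begin{prop}\label{wave}
The formulae
\[ \mu^{-1}\A=\End_{\E_M}(\M),\qquad \CL=\M/\mathfrak m_x\M \]
give a bijection between isomorphism classes of germs $(M,\M)$ at $x$ and of germs $(N,\A,\CL)$ along $Q$.
\end{prop}

\begin{proof}
Let $\M$ be given. By (L2) its endomorphism sheaf is locally the inverse image under $\mu$ of a copy of $\E_{\C^3}^{\rm op}$, which is isomorphic to $\E_{\C^3}$ by the formal adjoint. As $\mu$ embeds the compact set $Q$, these copies glue to a quantum twistor space near $Q$, with the given contact structure. Coordinates at $x$ form a regular sequence on $\gr\M$. Hence $\M/\mathfrak m_x\M$ is complete with graded pieces $\gr_k\M|_Q$, and it is a line.

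Now let $(N,\A,\CL)$ be given and take $M$ from Proposition~\ref{geom}. Near a point of $Q\subset\F$, consider triples consisting of an $\E_M$-module $\M$ of rank one along $\F$, an isomorphism $\mu^{-1}\A\cong\End(\M)$, and an isomorphism $\M/\mathfrak m_x\M\cong\CL$ of $\A$-modules. We claim that they exist locally and are unique up to a unique isomorphism.

The first two items exist by (L1) and (L2). After composing the second with conjugation by a suitable $\del_3^c$, the module $\M/\mathfrak m_x\M$ has the same exponent as $\CL$, and (L4) supplies the third. Given two triples, we identify their $\E_M$-modules by (L2). By (L3) the actions of $\A$ differ by conjugation with some $P\del_3^c$. Both restrictions to $x$ are isomorphic to $\CL$, so $c=0$, and $P$ gives an isomorphism respecting both actions. It is unique up to a constant by (L1). By (L4) exactly one constant respects the third item.

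The local triples therefore glue on a neighbourhood of $Q$ in $\F$. Since $\F\to M$ is proper, this contains all the fibres near $x$. The same uniqueness shows that the two constructions are mutually inverse.
\end{proof}

\section{Local Twistors as a Direct Image}

Let $\M$ be a wave module. We choose spin frames, so that $\F=M\times\CP^1\times\CP^1$, null covectors are $\xi_{AA'}=\lambda_A\tl_{A'}$, and $\gr_k\M=\CO(k+3,k)$. Cover each $\CP^1$ by its two standard affine lines, and let $(C_k,\delta)$ be the total complex of the resulting double \v Cech complex of $\M_k$. By Cartan's Theorem~B and completeness, $C_k/C_{k-1}$ is the same complex for $\CO(k+3,k)$. Its cohomology is read from \eqref{table}, and we regard it as a vector bundle $H^i_k$ on $M$. Completeness also gives
\begin{equation}\label{vanish}
H^0(C_{-1})=0,\qquad H^1(C_k)=0\quad(k\le-4).
\end{equation}
The coordinate vector fields $\del_i\in\E_M$ map $C_k$ to $C_{k+1}$. They commute with $\delta$ and with each other, and on symbols they act as multiplication by $\xi_i$.

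\subsection{The connection and its curvature}

The gaps in \eqref{table} show that the natural map
\[ T:=H^1(C_{-2}/C_{-5})\longrightarrow H^1(C_{-1}/C_{-4})\]
is an isomorphism. But $\del_i$ is another map between the same two groups, and it obeys the Leibniz rule. Hence it defines a connection $\nabla_i$ on $T$. There is an exact sequence
\[ 0\to S'\to T\to S\to0,\qquad S'=H^1_{-3},\quad S=H^1_{-2},\]
and we write $\bar t\in S$ for the image of $t\in T$, viewing it as a linear function of $\lambda$. The second fundamental form of $S'$ is multiplication by $\lambda_A\tl_{A'}$. It is therefore a form $e$ defining the conformal structure as in Section~1.1. Finally we have connecting homomorphisms
\[ a:H^0_0\to T,\qquad b:T\to H^2_{-5}.\]
At $x$, the maps \eqref{generic} are $a$ modulo $S'$ and $b$ restricted to $S'$. The following computation is the centre of the paper.

\begin{prop}\label{curv}
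Trivialise $H^1(\CP^1,\CO(-2))$ by the standard cocycle. Then the curvature of $T$ is
\begin{equation}\label{omega}
\Omega_{AA'BB'}\,t=\epsilon_{A'B'}\,a(\lambda_A\lambda_B\bar t)+\epsilon_{AB}\,\tl_{A'}\tl_{B'}\,b(t),
\end{equation}
where $b(t)\in H^1(\CP^1,\CO(-5))$ and the last term lies in $H^1(\CP^1,\CO(-3))=S'$.
\end{prop}

\begin{proof}
Represent $t$ and $\nabla_jt$ by $c,c_j\in C^1_{-2}$ with $\delta c,\delta c_j\in C_{-5}$. By definition of $\nabla$,
\begin{equation}\label{dc}
\del_jc=c_j+\delta u_j+r_j,\qquad u_j\in C^0_{-1},\quad r_j\in C^1_{-4}.
\end{equation}
Put $u_{ij}=\del_iu_j-\del_ju_i\in C^0_0$ and $r_{ij}=\del_ir_j-\del_jr_i\in C^1_{-3}$. Since the $\del_i$ commute,
\[ \del_ic_j-\del_jc_i=-\delta u_{ij}-r_{ij},\]
and the left side represents $\Omega_{ij}t$. We write bars for symbols. Taking symbols in \eqref{dc} and in its coboundary gives
\[ \delta\bar u_j=\xi_j\bar c,\qquad \delta\bar r_j=\xi_j\overline{\delta c}.\]
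Hence $\bar u_{ij}=\xi_i\bar u_j-\xi_j\bar u_i$ and $\bar r_{ij}=\xi_i\bar r_j-\xi_j\bar r_i$ are cocycles, and
\[ \Omega_{ij}t=-a(\bar u_{ij})-[\bar r_{ij}].\]

As $\gr_{-1}\M$ and $\gr_{-4}\M$ are acyclic, the classes of $\bar u_{ij}$ and $\bar r_{ij}$ depend only on $[\bar c]=\bar t$ and $[\overline{\delta c}]=b(t)$ respectively. So we may compute them from any representatives. On $\CP^1$ let $\gamma=1/\lambda_0\lambda_1$. Then $\lambda_A\gamma=\delta\gamma_A$ for the zero-cochains $\gamma_0=(0,1/\lambda_1)$ and $\gamma_1=(-1/\lambda_0,0)$, and
\[ \lambda_A\gamma_B-\lambda_B\gamma_A=-\epsilon_{AB}.\]
Taking $\bar c=\bar t\otimes\tilde\gamma$ and $\bar u_{AA'}=\lambda_A\bar t\otimes\tilde\gamma_{A'}$ gives
\begin{equation}\label{massey}
\bar u_{AA'BB'}=-\epsilon_{A'B'}\lambda_A\lambda_B\bar t .
\end{equation}
Taking $\overline{\delta c}=\gamma\otimes b(t)$ and $\bar r_{AA'}=\gamma_A\otimes\tl_{A'}b(t)$ gives $\bar r_{AA'BB'}=-\epsilon_{AB}\tl_{A'}\tl_{B'}b(t)$.
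\end{proof}

In any splitting $T=S'\oplus S$, the connection and curvature take the form
\begin{equation}\label{blocks}
\nabla=\begin{pmatrix}\nabla^{S'}&P\\ e&\nabla^S\end{pmatrix},\qquad
\Omega=\begin{pmatrix}F'+P\wedge e&\D P\\ \D e&F+e\wedge P\end{pmatrix}.
\end{equation}
By \eqref{omega}, $\Omega$ preserves $S'$, so $\D e=0$. Each splitting thus gives a Weyl connection. Changing the splitting by a section of $\Hom(S,S')=T^*M$ changes the Weyl connection by the corresponding one-form, so all Weyl connections arise.

\subsection{Parallel subbundles}

We next show that the spaces $K_0(\CL)$ and $K(\CL)$ propagate over space-time.

\begin{prop}\label{parallel}
There are parallel subbundles $K_0\subseteq K\subseteq T$, with fibres $K_0(\CL)$ and $K(\CL)$ at $x$, such that:
\begin{itemize}
\item $K_0$ is the smallest parallel subbundle containing $\im a$;
\item the sections of $K$ are the classes of cocycles of $C_{-2}$, and $b$ vanishes on $K$;
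\item the connection on $K/K_0$ is flat.
\end{itemize}
\end{prop}

\begin{proof}
An increasing union of coherent subsheaves of a vector bundle is coherent. If it is stable under a connection then it is a subbundle, because a coherent sheaf with a connection is locally free. We apply this twice, using the connecting homomorphisms
\[ a_k:H^0(C_k/C_{-1})\to T\quad(k\ge0),\qquad b_k:T\to H^2(C_{-5}/C_{-k})\quad(k\ge6).\]
By \eqref{table} these are maps of vector bundles, and their values at $x$ are the corresponding maps for $\CL$.

Let $K_0$ be the union of the images of the $a_k$. It consists of the classes $[\delta u]$ with $\delta u\in C_{-1}$. Since $\gr_{-1}\M$ is acyclic we can arrange that $\delta u\in C_{-2}$, and then $\nabla_i[\delta u]=[\delta\del_iu]$. So $K_0$ is a parallel subbundle, with fibre $K_0(\CL)$. For $k\ge1$ we have $H^0_k=\sum\xi_iH^0_{k-1}$, so $\im a_k$ is spanned by $\im a_{k-1}$ and its derivatives. This proves the first assertion.

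Let $\phi$ be an $\CO_M$-linear functional on the target of $b_k$. Then $\phi'(\beta)=\del_i(\phi(\beta))-\phi(\del_i\beta)$ is an $\CO_M$-linear functional on the target of $b_{k+1}$; here we use $H^2(C_{-4}/C_{-k})=H^2(C_{-5}/C_{-k})$. Applying $\delta$ to \eqref{dc} shows that $\nabla_i(\phi\circ b_k)=\phi'\circ b_{k+1}$. The functionals $\phi\circ b_k$ therefore span a parallel subbundle of $T^*$. Let $K$ be its annihilator. A class killed by every $b_k$ can be corrected order by order to a cocycle of $C_{-2}$, since $H^1_k=0$ for $k\le-4$, and the converse is clear. The same holds for $\CL$, and $K(\CL)$ injects into $T_x$ as in \eqref{vanish}. This proves the second assertion and identifies the fibre. It also gives $K_0\subseteq K$.

Finally, \eqref{omega} shows that $\Omega$ maps $K$ into $\im a\subseteq K_0$.
\end{proof}

\subsection{Neutral algebras}

Let $g$ be a metric in the conformal class and $\Box$ its scalar wave operator. The symbol of $\Box$ vanishes on $\F$, so it induces a map
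\[ \tau:\gr_k\M\to\gr_{k+1}\M.\]
This is the first quantum correction to the action of symbols. For a symbol $f$ we have $\tau(fm)=\{|\xi|^2,f\}m+f\tau(m)$, so $\tau$ is a transport equation along null geodesics. Transport of spinors by the Levi-Civita connection obeys the same rule. The difference is a section of $\CO(1,1)$, and we can write
\[ \tau=2\xi^i(\nabla^g_i+A_i)\]
for a one-form $A$ on $M$. Changing the identification $\gr_0\M=\CO(3,0)$ changes $A$ by an exact form.

\begin{definition}
The triple $(N,\A,\CL)$ is neutral if $\D A=0$, that is, if $\tau$ is Levi-Civita transport in a suitable gauge.
\end{definition}

This condition makes no reference to the curvature of $g$. By the next proposition it is also independent of the choice of $g$.

\begin{prop}\label{neutral}
We have $\Tr\Omega=4\,\D A$. In the neutral case the diagonal blocks of $\Omega$ in \eqref{blocks} are $\tilde\Psi$ and $\Psi$, and $\CL$ is generic if and only if neither Weyl spinor is null at $x$.
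\end{prop}

\begin{proof}
Split $T$ so that the Weyl connection is $\nabla^g$. Then $\nabla^{S'}$ and $\nabla^S$ are the spin connections plus a common one-form $A'$. Let $t$ be a section of $S'$, represented by $c\in C_{-3}$. Then $\Box c\in C_{-2}$, and its class in $S$ is $2e^i(\nabla^g_i+A_i)t$ by the definition of $\tau$.

We compute this class again from $\nabla$. In \eqref{dc} we now have $\delta\bar u_j=0$, so $u_j\in C_{-2}$ and we may absorb $\delta u_j$ into $c_j$. Applying \eqref{dc} once more, to $c_j$, shows that modulo $C_{-3}$ the cochain $\Box c$ is a representative in $C_{-2}$ of $g^{ij}\nabla_i\nabla_jt$ plus a term $\delta u$ with $u\in C^0_{-1}$. As $\Box c\in C_{-2}$, again $u\in C_{-2}$. So the class is the image of $g^{ij}\nabla_i\nabla_jt$ in $S$, which by \eqref{blocks} is $2e^i(\nabla^g_i+A'_i)t$. Hence $A=A'$, and $\Tr\Omega=\Tr F+\Tr F'=4\,\D A$.

By \eqref{omega} the $S$-block of $\Omega$ is $\epsilon_{A'B'}X_{ABC}{}^D$, where $X$ is $a$ modulo $S'$ and is symmetric in $ABC$. The $S'$-block has the mirror form, with a spinor $X'$ determined by $b|_{S'}$ and having the same kernel. Their traces lie in $\Lambda^+$ and $\Lambda^-$. If $\Tr\Omega=0$ then both traces vanish, so $X,X'$ are totally symmetric. Since $P\in V_{1,1}\otimes V_{1,1}$ has no component of type $V_{4,0}$ or $V_{0,4}$, \eqref{blocks} gives $X=\Psi$ and $X'=\tilde\Psi$. Thus the maps \eqref{generic} have rank two exactly when these spinors are not null.
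\end{proof}

\section{The Noncommutative Nonlinear Graviton}

We can now state the main result.

\begin{thm}\label{main}
There is a natural bijection between isomorphism classes of
\begin{itemize}
\item germs along $Q$ of quantum twistor spaces $(N,\A)$ with a line $\CL$ and an infinity twistor $I$;
\item germs $(M,x)$ of oriented conformal four-manifolds with a vacuum connection.
\end{itemize}
Here $N$ is the space of null geodesics of $M$. The neutral algebras correspond to Ricci-flat metrics, taken up to a constant factor. A generic line has exactly one infinity twistor.
\end{thm}

Together with Proposition~\ref{neutral} this gives a statement in which the infinity twistor does not appear.

\begin{corollary}\label{cor}
Germs of neutral quantum twistor spaces with a generic line correspond bijectively to germs of oriented Ricci-flat metrics, up to a constant factor, for which neither Weyl spinor is null at $x$. A conformal four-manifold with neither Weyl spinor null at $x$ arises from a neutral triple $(N,\A,\CL)$ if and only if it is conformally Ricci-flat near $x$.
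\end{corollary}

For example, the corollary applies at every point of the Schwarzschild and Kerr metrics, which have type D. The proof of the theorem occupies the next three subsections.

\subsection{From the algebra to the vacuum equations}

Suppose first that $\CL$ is generic. At $x$ we have
\[ \im a\subseteq K_0(\CL)\subseteq K(\CL)\subseteq\ker b .\]
The first space maps onto $S_x$ and the last meets $S'_x$ in zero. So all four are equal, and this space is the unique infinity twistor.

Now let $I$ be any infinity twistor. Since $K/K_0$ is flat, $I$ extends uniquely to a parallel subbundle of $K$, again called $I$, which is complementary to $S'$ near $x$. We use it to split $T$. Then $P=0$ in \eqref{blocks}, so $F$ is the restriction of $\Omega$ to $I$. As $b$ vanishes on $I$, \eqref{omega} becomes
\[ F_{AA'BB'}\,t=\epsilon_{A'B'}\,a(\lambda_A\lambda_B\bar t).\]
The right side is symmetric in $A$, $B$ and the index of $t$. By Lemma~\ref{vac}(a) we have $F\wedge e=0$, and so the splitting defines a vacuum connection. By Lemma~\ref{vac}(b) and Proposition~\ref{neutral}, it is metric exactly when the algebra is neutral.

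\subsection{From a vacuum to the algebra}\label{RS}

Given a vacuum connection, take $S,S'$ as in Lemma~\ref{vac}(b) and form the Rarita-Schwinger sequence
\begin{equation}\label{rs}
\Omega^0(S^*)\xrightarrow{\ \D\ }\Omega^1(S^*)\xrightarrow{\ \psi\mapsto\D\psi\wedge e\ }\Omega^3(S'^*)\xrightarrow{\ \D\ }\Omega^4(S'^*).
\end{equation}
It is a complex because $\D e=0$ and $F\wedge e=0$. Call the four bundles $E_0,\dots,E_3$. Let $\CR^i=\E_M\otimes E_i^*$ be the module of operators from $E_i$ to functions, filtered so that $E_i^*$ has degree $i-2$. Composition with \eqref{rs} gives a filtered complex
\[ \CR^3\to\CR^2\to\CR^1\to\CR^0 .\]
On each fibre $\CP^3$ of $P^*M$, its symbol complex in degree $k$ is
\begin{equation}\label{symb}
\CO(k-1)^2\to\CO(k)^8\to\CO(k+1)^8\to\CO(k+2)^2 .
\end{equation}
Let $\CZ=\ker(\CR^1\to\CR^0)$ and $\M=\CZ/\im\CR^2$.

\begin{lemma}\label{rslemma}
$\M$ is a wave module. There is a parallel map $j:S\to K\subseteq T$ which induces an isomorphism $S\cong H^1_{-2}$.
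\end{lemma}

\begin{proof}
The outer maps of \eqref{symb} have rank two everywhere. The middle one thus reduces to a map between bundles of rank six and degrees $6k+2$ and $6k+4$, whose determinant is an invariant quadratic form in $\xi$. For non-null $\xi$ it is the transpose of $\psi\mapsto\psi\wedge e$ on forms on $\ker\xi$, where the components of $e$ are the Pauli matrices $\sigma_i$. The equation $\psi\wedge e=0$ reads $\psi_i\sigma_l=\psi_l\sigma_i$. It implies $\psi_i\sigma_i=-\psi_l\sigma_l$ for $i\ne l$ (no sums), and hence $\psi=0$. So the determinant is a nonzero multiple of $|\xi|^2$.

It follows that the only homology of the symbol complex is a line bundle on $\F$, in position one. By completeness it equals $\gr_k\M$. For $k=-1$ the complex \eqref{symb} has no hypercohomology, so $\gr_{-1}\M$ is acyclic on the fibres. For $k=-2$ only the last term contributes, so $H^1(\gr_{-2}\M)=S$, of type $V_{1,0}$. These two facts force $\gr_{-2}\M=\CO(1,-2)$.

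Let $j$ be the restriction to $S=E_0^*\subset\CR^0_{-2}$ of the connecting map of $0\to\CZ\to\CR^1\to\CR^0\to0$, followed by the map to $H^1(\M_{-2})$. On symbols it is the isomorphism just found. For a section $t$ of $S$, the operator $\del_i\circ t-\nabla_it$ is $\sigma\mapsto(\nabla_i\sigma)(t)$. This is the image of a global section of $E_1^*\subset\CR^1_{-1}$. Hence $\del_ij(t)=j(\nabla_it)$ in $H^1(\M_{-1})$.
\end{proof}

Applying \eqref{omega} to sections of the parallel subbundle $j(S)$, on which $b=0$, shows that it contains $\im a$. Hence it contains $K_0$, and $I=j(S)_x$ is an infinity twistor. Proposition~\ref{wave} now gives a quadruple $(N,\A,\CL,I)$. The Weyl connection recovered from it in Section~5.1 induces the original connection on $\mathbb P(S)$, so it is the one we started with.

\subsection{Uniqueness}

It remains to start from $(\M,I)$, form its vacuum connection with $S=I$, and show that the module $\CZ/\im\CR^2$ of Section~\ref{RS} is isomorphic to $\M$.

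Since $I\subseteq K$, we can represent sections $t$ of $I$ by cocycles $c(t)\in C^1_{-2}$, depending $\CO_M$-linearly on $t$. By \eqref{vanish} there are unique $u_i(t)\in C^0_{-1}$ with
\begin{equation}\label{cu}
\del_ic(t)-c(\nabla_it)=\delta u_i(t),
\end{equation}
and these are again $\CO_M$-linear in $t$. Extending $\E_M$-linearly, $c$ becomes a one-cocycle of filtered maps $\CR^0\to\M$ and $u$ a zero-cochain of filtered maps $\CR^1\to\M$. Equation \eqref{cu} says that $\delta u$ is the composite of $\CR^1\to\CR^0$ with $c$. So $u$ restricts to a globally defined map $\CZ\to\M$.

Under this map the generators $E_2^*$ of $\CR^2$ go to global sections of $\M_0$. Their symbols are the components of $\xi\wedge\bar u\wedge e$, where $\bar u$ is regarded as a one-form with values in $S^*$. By \eqref{massey}, $\xi\wedge\bar u$ has type $V_{3,0}$, so these symbols vanish by Lemma~\ref{vac}(a). Since $H^0(C_{-1})=0$, the sections themselves vanish. We obtain a filtered map $\CZ/\im\CR^2\to\M$.

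The elements $(\xi_i\del_j-\xi_j\del_i)\otimes t$ of $\gr_0\CR^1$ lie in $\gr_0\CZ$, and by \eqref{massey} their images span the cubics in $\lambda$. These generate $\gr_0\M=\CO(3,0)$. Our map is thus a surjection of line bundles on each graded piece, and by completeness it is an isomorphism. By \eqref{cu} it takes $j(t)$ to the class of $\pm c(t)$, so it matches the infinity twistors. This completes the proof of Theorem~\ref{main}.\qed

\section{The Cosmological Constant}

A cosmological constant mixes the helicities $\pm3/2$. The local model should then be the operators on $\CO(1)\oplus\CO(-5)$, and the mixing turns out to begin at third order.

\begin{definition}
A doubled quantum twistor space with a line consists of a sheaf $\A$ on $N$ locally isomorphic to $M_2(\E_{\CP^3})$, an idempotent section $p$ of $\A_0/\A_{-3}$, and an $\A$-module $\CL$ of rank two along a Legendrian $Q\cong\CP^1\times\CP^1$, such that
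\[ p\,\gr_k\CL\cong\CO(k+3,k),\qquad(1-p)\,\gr_k\CL\cong\CO(k,k+3).\]
\end{definition}

Section~3 applies to these and produces a module $\M$ of rank two along $\F$. Indeed, (L2) was stated for any rank, and $\CL$ is locally a column of two copies of a module of rank one. A filtered automorphism of $M_2(\E)$ fixes the matrix units after a local conjugation, so that (L3) applies to it. The transport $\tau$ preserves the two summands of $\gr\M$, since its off-diagonal parts would be sections of $\CO(4,-2)$ and $\CO(-2,4)$. We call the doubled space \emph{neutral} if $\D A=0$ for each summand.

\begin{thm}\label{lambda}
Every germ of an Einstein metric in four dimensions arises from a neutral doubled quantum twistor space with a line. Conversely, if the conformal manifold of such a space has Weyl tensor invertible on $\Lambda^2$ at $x$, then it is conformally Einstein near $x$.
\end{thm}

\begin{proof}
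The construction of Section~4.1 gives a bundle $T$ of rank eight, with $S=S_1\oplus S_2$ and $S'=S'_1\oplus S'_2$. Here $S_1,S_2'$ have type $V_{1,0}$ and $S_2,S_1'$ have type $V_{0,1}$. The symbol computation in Proposition~\ref{curv} is made summand by summand. So $\Omega t$ is the expression \eqref{omega} in the first components of $\bar t$ and $b(t)$, plus its mirror image in the second components. None of this uses $p$ beyond its symbol.

\medskip\noindent\emph{The converse.} The idempotent acts on every $\M_k/\M_{k-3}$ and commutes with the $\del_i$. Hence $T=T_1\oplus T_2$ as a bundle with connection, and the maps \eqref{generic} are block diagonal. Projecting the curvature formula to $T_1$ gives \eqref{omega} with $a,b$ replaced by their diagonal blocks, and $T_2$ obeys the mirror formula. The proof of Proposition~\ref{neutral} now applies to each $T_i$. It shows that the maps \eqref{generic} are given by the Weyl spinors, so they have maximal rank near $x$. The classes of cocycles of $C_{-2}$ are stable under $\nabla$ and lie between $\im a$ and $\ker b$. As in Section~5.1, they form a parallel complement $K$ to $S'$.

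Write $K$ as the graph of a map $S\to S'$, and use its diagonal blocks to split $T_1$ and $T_2$. There remain blocks $u:S_1\to S_2'$ and $v:S_2\to S_1'$. For $s\in S_1$, both $\nabla(s+us)$ and the $\Lambda^+$ part of $\Omega(s+us)$ lie in $K$. In the notation of \eqref{blocks}, this gives
\[ P_1=v\,e_2\,u,\qquad \Psi_{AB}\,u=u\,\Psi_{AB},\]
where $\Psi_{AB}$ is viewed as an endomorphism of spinors. By invertibility the $\Psi_{AB}$ span $\mathfrak{sl}_2$, so $u$ is a scalar. Likewise $v$ is a scalar, and therefore $P_1$ is invariant under the spin group. By \eqref{blocks}, the curvature of the Weyl connection of $T_1$ has only the components $\Psi$, $\tilde\Psi$ and a scalar. So it is the Levi-Civita connection of an Einstein metric.

\medskip\noindent\emph{Existence.} Let $g$ be Einstein. Take $S=S'$ to be the bundle of Dirac spinors and $e$ to be Clifford multiplication. The curvature of $\nabla^g$ is $W-m^2e\wedge e$ for a constant $m$, where $W=\Psi\oplus\tilde\Psi$. Following \cite{T}, give $S$ the connection $\nabla^g+me$ and $S'$ the connection $\nabla^g-me$. Then $\D e=0$ and $F=W$, so \eqref{rs} is a complex. Its symbol complex is the sum of \eqref{symb} and its mirror image. The proof of Lemma~\ref{rslemma} gives a module $\M$ with the required graded pieces and a parallel map $j:S\to T$. We obtain $\A$ and $\CL$ as in Proposition~\ref{wave}, and must construct $p$.

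By (L2), $\gr\End(\M)$ consists of the endomorphisms of $\gr\M$ commuting with $\tau$. So projection to the first summand defines $p$ modulo $\A_{-1}$. Suppose that $p$ is defined modulo $\A_{-l}$, with $l=1$ or $2$. Local idempotent lifts $p_\alpha$ differ in degree $-l$ by off-diagonal terms, and these give a class
\[ \theta_l\in H^1(\F,\CO(3-l,-3-l))\]
and a mirror class, which is treated in the same way. If $\theta_l$ vanishes, write its cocycle as $\delta f$. Then $[\tau,f]$ is a global section of $\CO(4-l,-2-l)$ and so is zero. Thus $f$ comes from $\gr_{-l}\A$ and can be used to correct the $p_\alpha$. It is therefore enough to show that $\theta_1=\theta_2=0$.

Let $\Pi$ be the projection of $\CR^\bullet$ to its first chiral summand. The differential $D$ of $\CR^\bullet$ commutes with $\Pi$ except for the terms $D'$ involving $m$, which lower the filtration by one. Locally $\CR^\bullet$ is the sum of a contractible complex and a free resolution of $\M$. So $p_\alpha$ lifts to a chain map, which after a homotopy has the form $\Pi+h_\alpha$ with $h_\alpha$ of degree $-1$. The symbols satisfy
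\[ [\bar D,\bar h_\alpha]=-[\bar D',\Pi],\]
and $\theta_1$ is induced by the differences $\bar h_\alpha-\bar h_\beta$. Any other local solutions give the same class. On each fibre of $P^*M$ the equation is algebraic and invariant under the spin group, so $\theta_1$ restricts on each quadric to an invariant vector in $H^1(\CO(2,-4))=V_{2,2}$. Hence $\theta_1=0$.

For $\theta_2$, lift a section $\phi$ of $\CO(0,3)\subset\gr_0\M$ to $\M_0/\M_{-2}$. This is possible in a unique way since $\gr_{-1}\M$ is acyclic, and the lift is killed by $p$. Lift it further to local sections $\phi_\alpha$ with $p_\alpha\phi_\alpha=0$. Then $p(\phi_\alpha-\phi_\beta)=(p_\beta-p_\alpha)\phi$ in $\gr_{-2}\M$. So, up to sign, cup product with $\theta_2$ is the off-diagonal block
\[ H^0(\CO(0,3))\to H^1(\CO(1,-2))\]
of $a$ modulo $S'$. By the curvature formula applied to $j(S)$, this is an off-diagonal block of $F=W$, and so it vanishes. By Serre duality on the second factor of the quadric, $\theta_2=0$.

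Finally, the splitting of $T_i$ defined by the diagonal blocks of $j(S)$ induces on $S_i$ the diagonal block of $\nabla^g+me$, which is $\nabla^g$. Its partner on $S_i'$ is then also $\nabla^g$. Hence the curvature of each $T_i$ is trace-free, and the doubled space is neutral by Proposition~\ref{neutral}.
\end{proof}

\end{document}
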